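# Q-operators and quantum circuits: Fast-forwarding the Heisenberg spin chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quantum circuit of polynomial size that diagonalizes the periodic spin-½ Heisenberg chain. It follows that every Bethe state can be prepared in polynomial time, and that evolution for a time $t$ needs a number of gates polynomial in the length and in $\log t$. The proof starts from the description of the spectrum by Q-operators. From Baxter's equation we derive a sum rule for pairs of eigenstates. We deduce that any two eigenstates are distinguished, with an inverse polynomial margin, by a conserved charge that can be implemented efficiently. No string hypothesis is used and no states are excluded.

## 1 Introduction

The Heisenberg chain
$$\mathbf H=\sum_{k=1}^N\mathbb P_{k,k+1},\qquad \mathbb P_{N,N+1}=\mathbb P_{N,1},\tag{1.1}$$
with $\mathbb P$ the permutation of two spins, is the standard example of a solvable many-body system. Bethe's ansatz [1] and its algebraic version [2] trade a matrix of size $2^N$ for equations in at most $N$ unknowns. It is less clear what is gained computationally. A wave function with $m$ magnons is a sum of $m!$ plane waves, and the Bethe roots form complex and singular patterns that are hard to control uniformly.

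For free fermions a circuit of polynomial size maps product states to eigenstates [3]. Whether the states of an interacting chain can be prepared efficiently has been studied at length. The algorithm of [4] treats real Bethe roots, and its success probability decays like $1/m!$ [5]. The deterministic circuits of [6,7] treat general roots, at a cost exponential in $m$. The closest work to ours is that of Lutz, Piroli, Styliaris and Cirac [8], who proposed adiabatic evolution with a Hamiltonian built from conserved charges. They proved its efficiency for the XY chain and gave numerical evidence for Richardson–Gaudin models. For the XXZ chain they treated the lowest state of each magnetization.

A related question is which Hamiltonians can be *fast-forwarded*, that is, evolved for exponentially long times by polynomial circuits. Known examples include commuting, quadratic and permutation invariant Hamiltonians [9,10]. To our knowledge both questions have remained open for (1.1).

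Our approach is through the oscillator Q-operators of [11]. Frassek [12] diagonalized them by commuting their monodromy through the creation operators of the algebraic Bethe ansatz. This exhibits the polynomial of Bethe roots as the eigenvalue of an explicit operator. We use this in two ways: estimates of the operator control the roots of all states at once, and the Bethe vectors attach a bit string to each state.

In the following we prove three statements. Circuits use a fixed universal gate set and ancillas, and are generated by a classical algorithm in polynomial time. Errors are measured in operator norm.

**(I)** *There is an orthonormal basis $\psi_\lambda$, $\lambda\in\{\uparrow,\downarrow\}^N$, of joint eigenvectors of $\mathbf H$ and the transfer matrices, such that a unitary*
$$\mathbf U|\lambda\rangle=e^{i\alpha_\lambda}\psi_\lambda\tag{1.2}$$
*is implemented with error $\epsilon$ by $\mathrm{poly}(N,\log 1/\epsilon)$ gates.*

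**(II)** *Given $\lambda$, a classical algorithm computes $b$ digits of the transfer matrix eigenvalue and of the energy $E_\lambda$ in time $\mathrm{poly}(N,b)$. Conversely, given $\mathrm{poly}(N)$ digits of the Baxter polynomial of a highest weight state, it computes the label $\lambda$ in time $\mathrm{poly}(N)$.*

**(III)** *The evolution $e^{-it\mathbf H}$ is implemented with error $\epsilon$ by $\mathrm{poly}(N,\log(2+|t|),\log 1/\epsilon)$ gates.*

The main step is a bound on level repulsion, obtained from a sum rule. This sum rule is related to the functional orthogonality relations of [13]. Its positivity is modelled on the Petersson pairing for real projective structures, see [14]. The charges we use are boundary values of the quasi-local charges of [15]. Transporting eigenvectors by random phases is an idea from [16], see also [17].

The paper is arranged as follows. Section 2 recalls the Q-operators. Section 3 derives an exchange relation that makes the required charges accessible to a circuit. Section 4 proves level repulsion, and Section 5 deduces (I). Sections 6 and 7 prove (II) and (III). Three computations are deferred to the appendices.

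## 2 Q-operators and fused transfer matrices

We deform the chain by real inhomogeneities $|\xi_k|\le A$ and a twist $0\le\theta\le\pi/2$. Let $\vec S$ be the spin $n/2$ generators on $V_n=\mathbb C^{n+1}$. Put
$$L_k(z)=z-\xi_k+i\vec S\cdot\vec\sigma_k,\qquad \mathbf T_n(z)=\operatorname{tr}_{V_n}\!\big[e^{-2i\theta S_3}L_1(z)\cdots L_N(z)\big].\tag{2.1}$$
Thus $\mathbf T_0=\varphi(z)=\prod_k(z-\xi_k)$, and we set $\mathbf T_{-1}=0$. These operators commute with each other and with the number $m$ of down spins. As $\vec S$ and $-\vec S^{\,T}$ are unitarily equivalent, $\mathbf T_n(z)^\dagger=\mathbf T_n(\bar z)$. So there is an orthonormal joint eigenbasis, and the eigenvalues are real polynomials. We use bold letters for operators and plain letters for their eigenvalues.

For $\theta\neq0$ and $[\mathbf a,\bar{\mathbf a}]=1$ define
$$\mathbf q(z)=\langle\ell_1\cdots\ell_N\rangle,\qquad \ell_k=\begin{pmatrix}1&-i\mathbf a\\ \bar{\mathbf a}&z-\xi_k-i(\bar{\mathbf a}\mathbf a+\frac12)\end{pmatrix}_k .\tag{2.2}$$
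The bracket is the normalized oscillator trace with weight $e^{-2i\theta\bar{\mathbf a}\mathbf a}$. It is evaluated by Wick's theorem with $\langle\bar{\mathbf a}\mathbf a\rangle=(e^{2i\theta}-1)^{-1}$. The operator $\mathbf p(z)$ is obtained by flipping all spins and the sign of $\theta$. The eigenvalues $q,p$ are monic of degrees $m$ and $N-m$, and the Q-functions are $Q_+=e^{\theta z}q$ and $Q_-=e^{-\theta z}p$.

We rely on three published results.

**(a)** [11] The operators $\mathbf q,\mathbf p,\mathbf T_n$ form a commuting family. With $u_\pm=z\pm i(n+1)/2$ one has
$$2i\sin\theta\;T_n(z)=Q_+(u_+)Q_-(u_-)-Q_+(u_-)Q_-(u_+).\tag{2.3}$$

**(b)** [12] Suppose that $z_j-z_l\ne0,\pm i$ for $j\neq l$ and
$$\frac{\varphi(z_j+\frac i2)}{\varphi(z_j-\frac i2)}=e^{2i\theta}\prod_{l\ne j}\frac{z_j-z_l+i}{z_j-z_l-i}.\tag{2.4}$$
Then $\mathbf q(z)$ multiplies the Bethe vector $B(z_1)\cdots B(z_m)|{\uparrow\cdots\uparrow}\rangle$ by $\prod_j(z-z_j)$. Here $B$ is the lowering entry of the monodromy for $n=1$, and the Bethe vector also diagonalizes $\mathbf T_1$ [2]. The spin-flipped statement holds for $\mathbf p$.

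**(c)** [18] For $\theta=0$ and $\xi=0$ the family $\mathbf T_1(z)$ has simple spectrum on the highest weight vectors. For such an eigenvector with $m$ down spins, Baxter's equation
$$T_1(z)Q(z)=\varphi(z+\tfrac i2)Q(z-i)+\varphi(z-\tfrac i2)Q(z+i)\tag{2.5}$$
has monic polynomial solutions $q_0,p_0$ of degrees $m$ and $N+1-m$. We call $q_0$ the Baxter polynomial of the state.

Results (a) and (b) are written for $\xi=0$ in the references. Their proofs use relations that hold site by site, and apply unchanged with inhomogeneities.

By (2.3) both Q-functions solve (2.5). Consequently, with $u=z+i(n+1)/2$,
$$T_1(u)T_n(z)=\varphi(u+\tfrac i2)T_{n-1}(z-\tfrac i2)+\varphi(u-\tfrac i2)T_{n+1}(z+\tfrac i2).\tag{2.6}$$
The Plücker identity applied to (2.3) gives
$$T_n(z+\tfrac i2)T_n(z-\tfrac i2)=\varphi(u_+)\varphi(u_-)+T_{n-1}(z)T_{n+1}(z).\tag{2.7}$$
Both relations extend to $\theta=0$ by continuity. In the situation of (c), relation (2.6) shows that
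$$i(N+1-2m)\,T_n(z)=p_0(u_+)q_0(u_-)-p_0(u_-)q_0(u_+).\tag{2.8}$$
In that situation the coefficient of $z^{N-2}$ in $T_1$ is $\frac34N-S(S+1)$, where $S$ is the total spin. Hence $\mathbf T_1$ and $m$ have simple joint spectrum on the whole space.

## 3 The Yang–Baxter relation at the singlet point

On the real axis $T_n$ can be exponentially small compared with the norm of its Lax operators. We therefore work with the charges
$$\mathbf t_n(x)=\frac{\mathbf T_n(x+\frac i2)}{\varphi(x+i\frac{n+1}2)},\qquad \mathbf W_n(z)=\frac{\mathbf T_n'(z)\,\mathbf T_n(z-i)}{\Phi_n(z)},\tag{3.1}$$
where $\Phi_n(z)=\varphi(z+i\frac n2)\varphi(z-i\frac{n+2}2)$. Note that $\mathbf t_0=1$.

In this section $P$ denotes a polynomial in $N$ and $n$. We call an operator *tame* if it is a sum of at most $P$ terms
$$c\,\operatorname{tr}_V[\,g\,M_1\cdots M_N].$$
Here $|c|,\dim V\le P$, the matrix $g$ is unitary on $V$, and $M_k$ acts on $V$ and site $k$ with norm at most $1+1/N$. A tame operator has polynomially bounded norm and can be implemented efficiently, see Appendix C.

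We show that $\mathbf t_n(x)$ and $\mathbf W_n(x)^\dagger$ are tame for real $x$. The eigenvalues of $\vec S\cdot\vec\sigma$ are $n/2$ and $-n/2-1$. Hence $L_k(x+\frac i2)/(x-\xi_k+i\frac{n+1}2)$ is unitary. So $\mathbf t_n(x)$ is tame and $|t_n|\le n+1$.

For $\mathbf W_n$ take two auxiliary spaces $V_n\otimes V_n$, with total spin $\vec J$, and one site with $\xi_k=0$. At separation $i$ the R-matrix degenerates to $J^2$. The Yang–Baxter relation becomes
$$J^2\,L^{(1)}(x+i)L^{(2)}(x)=L^{(1)}(x)L^{(2)}(x+i)\,J^2,\tag{3.2}$$
as we verify in Appendix A. Put
$$M=\frac{L^{(1)}(x+i)L^{(2)}(x)}{(x-i\frac n2)(x+i\frac{n+2}2)} .$$
Since $L(x+i)^\dagger L(x)=(x+i\frac n2)(x-i\frac{n+2}2)$, relation (3.2) gives
$$M^\dagger J^2M=J^2.\tag{3.3}$$
Moreover $\|M\|\le3$. On the singlet, where $\vec S^{(2)}=-\vec S^{(1)}$, the operator $M$ acts as the identity.

Let $\Pi_0$ project on the singlet and let $\Gamma=\sqrt{J^2}+\Pi_0/(3N)$. By (3.3), $\Gamma M\Gamma^{-1}$ is block triangular with unitary diagonal blocks. Its off-diagonal block has norm at most $1/N$. The matrix $\Gamma$ commutes with the twist and has polynomial condition number.

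Now $\mathbf W_n(x)^\dagger$ is a sum of $N$ traces of products of such factors. In each trace one $L^{(2)}$ is replaced by its derivative $1$, and the norm of that factor can be absorbed in $c$. Thus $\mathbf W_n(x)^\dagger$ is tame.

A sufficiently small complex change of $\xi$ and $\theta$, of inverse polynomial size, changes each factor by at most $1/N$. So these charges and their adjoints continue analytically to such a neighbourhood. They and their first derivatives in $\xi,\theta$ are polynomially bounded there, uniformly in $\theta$.

## 4 From Q-functions to level repulsion

In this section either $0<\theta\le\pi/2$, or $\theta=0$ and $\xi=0$. The letter $P$ denotes a quantity bounded by a universal polynomial in $N$, $A$ and, if $\theta>0$, in $1/\theta$. It may grow from line to line. We prove the following.

**(R)** *Let $T_n$ and $\tilde T_n$ be the eigenvalues on two joint eigenvectors with the same $m$, and let $T_1\ne\tilde T_1$. Then there are $1\le n\le P$ and a real $x$ such that*
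$$|t_n(x)-\tilde t_n(x)|+|W_n(x)-\tilde W_n(x)|\ge1/P .$$

We use Bernstein's inequality for rational functions [19]. If $f$ is bounded on $\mathbb R$ and has poles $\beta_j$, counted with multiplicity, then
$$|f'(x)|\le\sum_j\frac{2|\operatorname{Im}\beta_j|}{|x-\beta_j|^2}\;\sup_{\mathbb R}|f|.\tag{4.1}$$

Define
$$\delta=T_1-\tilde T_1,\qquad w(u)=\frac{\delta(u)}{\varphi(u+\frac i2)\varphi(u-\frac i2)},\qquad d=\sup_{\mathbb R}|t_1-\tilde t_1|>0 .$$
Apply the maximum principle to $\delta(u)/\varphi(u+\frac i2)$ above the line $\operatorname{Im}u=\frac12$, and to $\delta(u)/\varphi(u-\frac{3i}2)$ below it. This gives $|\delta(u)|\le d\,(|u|+A+\frac32)^N$. With $R_0=N(A+2)$ it follows that
$$|\delta(u)|\le e\,d\,R_0^N\,(|u|/R_0)^{\deg\delta}\qquad(|u|\ge R_0).\tag{4.2}$$

The two leading coefficients of $T_1$ depend only on $m$, so $\deg\delta\le N-2$. If $\theta=0$ and the total spins differ, the coefficient of $u^{N-2}$ in $\delta$ has modulus at least one. Then (4.2) gives $d\ge1/(eR_0^2)$ and (R) holds. So for $\theta=0$ we may assume equal spins, and then $\deg\delta\le N-3$.

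Let $|\operatorname{Im}z|\le\frac12$ and $|u_+|\ge P$. For $\theta>0$, Appendix B shows that the coefficient of $z^{m-j}$ in $q$ is at most $P^j$ in modulus, and likewise for $p$. By (2.3), $|T_n(z)|\le P|u_+|^N$ for all $n$. For $\theta=0$ the definition (2.1) gives $|T_n(z)|\le(n+1)(|u_+|+2)^N\le P|u_+|^{N+1}$. In both cases (4.2) yields a polynomial $P_1>A+1$ such that, for all $n\ge0$,
$$|w(u_\pm)|\big(|T_n(z)|+|\tilde T_n(z)|\big)\le\frac{P_1d}{|u_+|^2}\qquad\big(|\operatorname{Im}z|\le\tfrac12,\ |u_+|\ge P_1\big).\tag{4.3}$$

### 4.1 Baxter's equation: A sum rule

For real $x$ and $u=x+i(n+1)/2$ let
$$\rho_n(x)=|w(u)|^2\,T_n(x)\tilde T_n(x).$$
In particular $\rho_0=|t_1-\tilde t_1|^2$. We claim that
$$\sum_{n\ge0}\int_{\mathbb R}\rho_n(x)\,dx=0.\tag{4.4}$$
The sum converges absolutely by (4.3). To evaluate it, put $G_{-1}=0$ and
$$G_n(z)=\frac{T_{n+1}(z+\frac i2)\tilde T_n(z)-\tilde T_{n+1}(z+\frac i2)T_n(z)}{\varphi(z+i\frac{n+2}2)}\;w\big(z-i\tfrac{n+1}2\big).$$
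Multiply (2.6) by $\tilde T_n$ and subtract the same expression with the two states exchanged. Since $\overline{w(u)}=w(\bar u)$, we obtain
$$\rho_n(x)=G_n(x)-G_{n-1}(x-\tfrac i2).\tag{4.5}$$

The function $G_n$ is $O(|z|^{-2})$ at infinity. It has no poles for $-\frac12\le\operatorname{Im}z\le0$. The only candidates are the zeros of $\varphi(z)$ for $n=0$, and these are cancelled by $T_0=\tilde T_0=\varphi$. Shifting contours, the sum in (4.4) up to $n$ equals $\int G_n$.

It remains to let $n\to\infty$ at fixed parameters. For $\theta>0$ the bounds above give $G_n(x)=O(|u|^{-2})$. For $\theta=0$, formula (2.8) shows that $T_n(z)$ is a polynomial of degree $N+1$ in $(z,n)$ whose top degree part depends only on the spin. So the numerator of the fraction in $G_n$ is $O(|u|^{2N+1})$, while $w=O(|u|^{-N-3})$. Again $G_n(x)=O(|u|^{-2})$. In both cases $\int G_n=O(1/n)$, which proves (4.4).

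### 4.2 A change of sign

Let $\mu=\max_{n,x}|\rho_n(x)|$. The maximum exists by (4.3), and $\mu\ge d^2$. Each $\rho_n$ has at most $4N$ poles, at distance at least $\frac12$ from the real axis. By (4.1), $|\rho_n'|\le16N\mu$, and therefore
$$\sum_n\int|\rho_n|\ge\frac{\mu}{16N}.$$
By (4.4) half of this mass is negative.

By (4.3) the region $|u|\ge R\ge P_1$ carries mass $O(P_1^2\mu/R^2)$. Choose a polynomial $R$ for which this is at most $\mu/(64N)$. The remaining region consists of at most $2R$ intervals of length at most $2R$. As $\rho_0\ge0$, there are $1\le n<2R$ and $|x_0|<R$ with
$$\rho_n(x_0)\le-\mu/P_2,\qquad P_2=256NR^2.\tag{4.6}$$

Thus $T_n$ and $\tilde T_n$ have opposite signs at a point of nearly maximal weight. We now show that the charges (3.1) detect this.

### 4.3 The maximum principle

Fix $n$ and $x_0$ as in (4.6). Let $\varepsilon$ be the largest of the suprema over $\mathbb R$ of $|W_n-\tilde W_n|$ and of $|t_j-\tilde t_j|$ for $j=n-1,n,n+1$. We must show that $\varepsilon\ge1/P$. So we may assume that all error terms $P\varepsilon$ below are smaller than $\frac18$.

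On the strip $\Sigma=\{0\le\operatorname{Im}z\le\frac12\}$ define
$$y(z)=\frac{T_{n-1}(z-\frac i2)T_{n+1}(z-\frac i2)}{\Phi_n(z)},\qquad 1+y(z)=\frac{T_n(z)T_n(z-i)}{\Phi_n(z)}.\tag{4.7}$$
The second formula is (2.7). On the two boundary lines we have
$$y(x)=\bar t_{n-1}\bar t_{n+1}\frac{\varphi(x-i\frac n2)}{\varphi(x+i\frac n2)},\qquad 1+y(x+\tfrac i2)=|t_n|^2,$$
$$W_n(x+\tfrac i2)=\bar t_n\Big(t_n'+t_n\,\frac{\varphi'}{\varphi}\big(x+i\tfrac{n+1}2\big)\Big).$$
The rational functions $y$ and $W_n$ are regular and bounded on $\Sigma$. Section 3, inequality (4.1) and the maximum principle therefore give
$$|y|,\ |y'|,\ |W_n|\le P,\qquad |y-\tilde y|+|W_n-\tilde W_n|\le P\varepsilon\qquad\text{on }\Sigma.\tag{4.8}$$

Continue the weight analytically, and introduce a second function:
$$F(z)=w(u_+)w(u_-)\,T_n(z)\tilde T_n(z),\qquad F_1(z)=w(u_+)w(u_-)\big(T_n(z)-\tilde T_n(z)\big)^2 .$$
On the real line $F=\rho_n$. On the upper boundary of $\Sigma$, at $z=x+\frac i2$, the definitions give
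$$|w(u_+)w(u_-)\Phi_n|^2\,|y\tilde y|=|\rho_{n-1}(x)\rho_{n+1}(x)|\le\mu^2.\tag{4.9}$$
Hence $|F^2y\tilde y|\le\mu^2(n+1)^4$ on both boundary lines.

The function $F^2y\tilde y$ is regular and bounded on $\Sigma$. Indeed, $F$ has poles there only for $n=1$, at the zeros of $\varphi(z-\frac i2)$, and then both $y$ and $\tilde y$ contain this factor. So
$$|F|^2|y\tilde y|\le\mu^2(n+1)^4\qquad\text{on }\Sigma.\tag{4.10}$$

Choose a polynomial $R'>R$ with $P_1^2/R'^4\le1/P_2$. Consider the box
$$\mathcal B=\{|\operatorname{Re}z|\le R',\ |\operatorname{Im}z|\le\tfrac12\}.$$
Let $\mathcal G$ be the union of those components of $\{z\in\mathcal B\cap\Sigma:|1+y|>\frac12\}$ that meet the top side. We claim that the ratio $r=T_n/\tilde T_n$ satisfies
$$|r-1|\le P\varepsilon\qquad\text{on the closure of }\mathcal G.\tag{4.11}$$

At points of $\mathcal G$ on the top side this holds because $r=t_n/\tilde t_n$ and $|t_n|^2>\frac12$. Wherever $|1+y|\ge\frac14$, the function $r$ is analytic and nonzero, and by (4.8)
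$$\Big|\frac{r'}r\Big|=\Big|\frac{W_n}{1+y}-\frac{\tilde W_n}{1+\tilde y}\Big|\le P\varepsilon .$$
Cut $\mathcal B\cap\Sigma$ into polynomially many rectangles, so small that $y$ varies by at most $\frac14$ on each. Every point of $\mathcal G$ is joined to a point of $\mathcal G$ on the top side by a chain of distinct rectangles meeting $\mathcal G$. This gives a path of length at most $P$ on which $|1+y|\ge\frac14$. Integrating $r'/r$ along it proves (4.11).

Let $\mathcal U$ be the interior of $\mathcal B$ with the closures of $\mathcal G$ and of its mirror image removed. Since $r(x_0)<0$, we have $x_0\in\mathcal U$. The possible poles of $F_1$ lie on the top side at points with $y=0$, or at their mirror images. So $F_1$ is analytic on the closure of $\mathcal U$.

As $F_1(\bar z)=\overline{F_1(z)}$, it suffices to estimate $F_1$ on the part of $\partial\mathcal U$ in $\Sigma$. There are three kinds of points.

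1. At a point in the closure of $\mathcal G$ we have $|1+y|=\frac12$. Hence $|y|\ge\frac12$ and $|\tilde y|\ge\frac14$. By (4.10) and (4.11), $|F_1|=|F|\,|r-1|^2/|r|\le P\varepsilon^2\mu$.
2. At a point of the top side outside $\mathcal G$ we have $|1+y|\le\frac12$, so the same lower bounds on $|y|$ and $|\tilde y|$ hold. There $|T_n-\tilde T_n|^2=|\Phi_n|\,|t_n-\tilde t_n|^2$. By (4.9), $|F_1|\le3\varepsilon^2\mu$.
3. On the vertical sides (4.3) gives $|F_1|\le\mu/P_2$.

On the other hand, (4.6) implies
$$F_1(x_0)\ge-4\rho_n(x_0)\ge4\mu/P_2 .$$
The maximum principle on $\mathcal U$ now forces $P\varepsilon^2\ge4/P_2$. This proves (R).

## 5 From level repulsion to circuits

From here on $P$ denotes a polynomial in $N$ alone. Let $\Lambda=CN$ with a large absolute constant $C\ge8$. We connect the Heisenberg chain to free spins along two legs:
$$\xi_k=s\Lambda k,\quad\theta=s\pi/2\quad(0\le s\le1),\qquad\text{then}\qquad \xi_k=k/\eta,\quad\theta=\pi/2\quad(1/\Lambda\ge\eta\ge0).\tag{5.1}$$

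### 5.1 A uniform gap

We claim that on each leg there are commuting Hermitian operators $\mathbf O_1,\dots,\mathbf O_K$, with $K\le P$, that have the following properties.

- They are linear combinations of tame members of the commuting family and their adjoints.
- Their norms and their derivatives along the leg are at most $P$.
- Their joint spectrum is simple, and any two joint eigenvalues differ by at least $\gamma=1/P$ in some component.

We use two standard facts. The joint spectrum of a continuous commuting Hermitian family, counted with multiplicity, is continuous. Where it is simple, the derivative of an eigenvalue is the expectation value of the derivative of the operator.

Consider the first leg. By (4.1) the $x$-derivatives of $t_n$ and $W_n$ are at most $P/(1+x^2)$ for $n\le P$. So in (R) we may restrict $x$ to a fixed set of polynomially many points, equally spaced in $\arctan x$. Take as $\mathbf O_a$ the real and imaginary parts of the corresponding charges, together with $m$.

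At $s=0$ the claim follows from (R) and (c). By the derivative bounds of Section 3, half of this gap persists for $s\le s_0$, where $s_0$ is an inverse polynomial in $N$.

For $s\ge s_0$ both $A$ and $1/\theta$ are polynomial in $N$, so (R) applies uniformly after enlarging the family. If $T_1=\tilde T_1$, all $T_n$ agree by (2.6). Hence two joint eigenvalues either coincide or are $1/P$ apart. By continuity their multiplicities are constant in $s$, and so equal to one.

On the second leg take $\mathbf O_k=\operatorname{Re}\big(i\,\mathbf t_1(\xi_k)\big)$. The factor of $\mathbf t_1(\xi_k)$ at site $k$ is the permutation with the auxiliary space. The factor at a site $j\ne k$ is $(k-j+i\eta\mathbb P)/(k-j+i\eta)$. Therefore $\mathbf O_k=\sigma_k^z$ at $\eta=0$, and $\|\partial_\eta\mathbf O_k\|\le4N$. The eigenvalues stay within $\frac12$ of $\pm1$, which proves the claim.

At $\eta=0$ the eigenvectors are the product states $|\lambda\rangle$. Continuation along (5.1) defines rank one projectors $\Pi_\lambda$, and at $s=0$ it defines the vectors $\psi_\lambda$.

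### 5.2 Transport

Let $s,s'$ be nearby points on one leg. Choose $\tau=1/P$ with $2\tau\|\mathbf O_a\|\le1$. For signs $e_{aj}=\pm1$, where $a\le K$ and $j\le M$, put
$$\mathbf V_e(s)=\prod_{a,j}e^{i\tau e_{aj}\mathbf O_a(s)} .$$
Write $o_a^\lambda$ for the eigenvalues. Averaging over the signs gives
$$\mathbf X=2^{-KM}\sum_e\mathbf V_e(s')\mathbf V_e(s)^\dagger=\sum_{\lambda,\nu}\prod_a\cos^M\!\big(\tau[o_a^\lambda(s')-o_a^\nu(s)]\big)\,\Pi_\lambda(s')\Pi_\nu(s).\tag{5.2}$$

Take $|s'-s|\le1/(PM)$, small enough that $\|\mathbf X-1\|\le\frac12$ and that no eigenvalue moves by more than $\gamma/2$. The terms with $\lambda\ne\nu$ then have total norm at most
$$\kappa=4^N\cos^M(\tau\gamma/2).$$
For small $\kappa$ the sum of the terms with $\lambda=\nu$ is invertible, with singular values at least $\frac13$. Its unitary polar factor maps the range of $\Pi_\lambda(s)$ to that of $\Pi_\lambda(s')$ for every $\lambda$. The polar factor of $\mathbf X$ differs from it by $O(\kappa)$.

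By Appendix C the polar factor of $\mathbf X$ is implemented with error $\kappa$ by $\mathrm{poly}(N,M,\log1/\kappa)$ gates. Both legs together need $PM$ steps. Since $\kappa$ decays exponentially in $M/P$, a choice $M=\mathrm{poly}(N,\log1/\epsilon)$ makes the total error at most $\epsilon$. Running the steps from $\eta=0$ to $s=0$ proves (I).

## 6 Solving the Bethe equations

We now compute the eigenvalues belonging to a label $\lambda$. The unknown is the vector $v\in\mathbb C^N$ of non-leading coefficients of $q$ and $p$. Write $f^\pm(z)=f(z\pm\frac i2)$. By (2.3) with $n=0$, the vector $v$ solves the $N$ quadratic equations
$$\frac{e^{i\theta}q^+p^--e^{-i\theta}q^-p^+}{2i\sin\theta}=\varphi.\tag{6.1}$$

### 6.1 Bethe vectors: The starting point

At $s=1$ let $j,l$ run over the down spins of $\lambda$, and put $z_j=\xi_j+\zeta_j$. The equations (2.4) become
$$\zeta_j=\frac{1-b_j}{2i(1+b_j)},\qquad b_j=\prod_{l\ne j}\frac{z_j-z_l+i}{z_j-z_l-i}\prod_{k\ne j}\frac{z_j-\xi_k-\frac i2}{z_j-\xi_k+\frac i2},\tag{6.2}$$
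where $k$ runs over all sites.

On the unit polydisc $b_j=1+O(N/\Lambda)$. For large $C$ the right-hand side therefore maps it into the polydisc of radius $\frac1{10}$. By Cauchy's estimate it is a contraction there. Iteration gives $b$ digits of the fixed point in time $\mathrm{poly}(N,b)$. The fixed point exists along the whole second leg and is analytic in $\eta$.

As $\eta\to0$, the operator $B(z_j)/\prod_{k\ne j}(z_j-\xi_k)$ tends to $i\sigma_j^-$. So for small $\eta$ the Bethe vector is nonzero and spans the range of $\Pi_\lambda$. By (b) the eigenvalue of $\mathbf q$ on it is $\prod_j(z-z_j)$. By analyticity this is the eigenvalue along the whole leg. The same argument with the up spins gives $p$. Thus we can compute $v$ at $s=1$.

### 6.2 Continuation

Fix a point of the first leg. There the operator $\sum_a(\mathbf O_a-o_a^\lambda)^2$ has the simple eigenvalue $0$, and all its other eigenvalues are at least $\gamma^2$. Keep the numbers $o^\lambda_a$ fixed and let $(\xi,\theta)$ vary in a complex polydisc of radius $1/P$. By Section 3 the operator changes by at most $\gamma^2/4$.

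Its Riesz projector therefore continues $\Pi_\lambda$ analytically, with rank one and norm at most $2$. This projector commutes with $\mathbf T_1$, $\mathbf q$ and $\mathbf p$. On the polydisc we conclude that

- the coefficients of $T_1$ are analytic and bounded by $2^P$;
- the vector $v$ is analytic for $\theta\ne0$ and bounded by $2^P|\theta|^{-N}$, by Appendix B.

Choose $s_1=1/P$ such that these polydiscs contain the complex discs of radius $4s_1$ in the variable $s$.

For $s\ge s_1$ the $\xi_k$ are separated by $1/P$. They are therefore analytic functions of the coefficients of $\varphi$ in a ball of radius $2^{-P}$. On this ball $v$ is an analytic right inverse of the map on the left of (6.1). By Cauchy's estimate, the inverse of the Jacobian of (6.1) has norm at most $2^P$.

This bound has two consequences. First, Newton's method converges quadratically from a distance $2^{-P}$, so $P$ digits of $v(s)$ can be refined to $b$ digits in time $\mathrm{poly}(N,b)$. Second, the Taylor coefficients of $v$ at $s$ are found recursively by solving linear systems with this Jacobian. Each order loses only polynomially many digits.

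The series of $v$ at $s\geq s_1$ is bounded by $2^P$ on a disc of radius $s_1/2$. Polynomially many terms therefore give $v(s-s_1/4)$ to within $2^{-P}$, and Newton's method restores the precision. After polynomially many steps we reach $s_1$.

At $s_1$ we compute the Taylor series of $T_1$ from (2.3). It is bounded by $2^P$ on a disc of radius $4s_1$. Summing $\mathrm{poly}(N,b)$ terms gives $b$ digits of $T_1$ at $s=0$. There $\mathbf t_1(0)$ is the unitary shift operator, and
$$\mathbf H=N+i\,\mathbf t_1'(0)\,\mathbf t_1(0)^{-1}.\tag{6.3}$$
This proves the first half of (II).

Statement (III) now follows from
$$e^{-it\mathbf H}=\mathbf U\Big(\sum_\lambda e^{-itE_\lambda}|\lambda\rangle\langle\lambda|\Big)\mathbf U^\dagger.\tag{6.4}$$
The middle factor is implemented by computing $O(\log(2+|t|)+\log1/\epsilon)$ digits of $E_\lambda$ reversibly, applying the phase, and uncomputing. The phases $\alpha_\lambda$ cancel.

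## 7 The other direction

Let $\psi_\lambda$ be a highest weight state with Baxter polynomial $q_0$, so that $m\le N/2$. To recover $\lambda$ we need a form of (6.1) that is regular at $\theta=0$. Divide with remainder,
$$p=h\,q+2i\sin\theta\,f,\qquad\deg f<m .$$
Then (6.1) becomes
$$\chi\,q^+q^-+e^{i\theta}q^+f^--e^{-i\theta}q^-f^+=\varphi,\qquad \chi=\frac{e^{i\theta}h^--e^{-i\theta}h^+}{2i\sin\theta}.\tag{7.1}$$
The polynomial $\chi$ is monic of degree $N-2m$. We regard (7.1) as $N$ equations for the $N$ free coefficients of $(q,\chi,f)$.

On the polydisc around $(\xi,\theta)=0$ from Section 6.2, these coefficients can have poles only along $\theta=0$. We show that there are none.

As $(\xi,\theta)\to0$, every limit of a rescaling of $q$ solves (2.5) and has degree at most $m$. By (c) it is a multiple of $q_0$. Hence $q\to q_0$.

At the limit point, the left-hand side of (7.1) is an injective linear function of $(\chi,f)$. Indeed, an element of the kernel satisfies $\chi=(f/q_0)^+-(f/q_0)^-$. The right-hand side vanishes at infinity, so $\chi=0$. Then $f/q_0$ is periodic, so $f=0$. Thus $\chi$ and $f$ are also bounded near the origin. The poles are absent, and the maximum principle in $\theta$ bounds $(q,\chi,f)$ by $2^P$ on the polydisc.

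Exchanging two neighbouring inhomogeneities conjugates the commuting family by an R-matrix. As the eigenvalue is simple at the origin, $(q,\chi,f)$ is symmetric in the $\xi_k$. It is therefore analytic in the coefficients of $\varphi$, in a ball of radius $2^{-P}$ around each point with $0\le s\le s_1$. As before, the inverse Jacobian of (7.1) is bounded by $2^P$ at these points.

Given $P$ digits of $q_0$, we solve the linear equations (7.1) for $(\chi,f)$ at $s=0$. Their matrix consists of columns of the Jacobian, so only polynomially many digits are lost. We continue as in Section 6.2 to $s_1$ with (7.1), and from there to $s=1$ with (6.1). The signs of $\operatorname{Re}(i\,t_1(\xi_k))$ at $s=1$ are the bits of $\lambda$. This completes the proof of (II). Together with (I), it prepares any highest weight state from its Bethe roots in polynomial time.

## 8 Conclusion

We have shown that the Heisenberg chain is diagonalized by a polynomial circuit and can be fast-forwarded exponentially. The Q-operators enter in three places. Their Wronskian gives the sum rule, their oscillator form bounds the Bethe roots uniformly, and their action on Bethe vectors fixes the labels. The argument never locates individual roots of the periodic chain, so deformed strings and singular solutions need no separate treatment.

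We have not optimized the degrees of the polynomials. They are large, and the circuits are not proposed for practical use in this form. It would be interesting to find the true size of the gap in (R). We have also not treated the XXZ chain or chains of higher rank, where an analogue of (4.4) would be the first step.

## Appendices

### A Proof of the exchange relation

Let $K_a=\vec S^{(a)}\cdot\vec\sigma$ for $a=1,2$, so that $K_a^2+K_a=\frac n2(\frac n2+1)$. Put $Z=K_1+K_2+1$ and $\Delta=K_1-K_2$. Subtracting the two quadratic relations gives $Z\Delta=-\Delta Z$. The same quadratic relation for the total spin gives $J^2=Z(Z-1)$. Expanding, one finds
$$L^{(1)}(x+i)L^{(2)}(x)=Y-\tfrac12\Delta(Z-1),\qquad L^{(1)}(x)L^{(2)}(x+i)=Y-\tfrac12\Delta(Z+1),$$
where
$$Y=x(x+i)+(ix-\tfrac12)(Z-1)-\tfrac14\big((Z-1)^2-\Delta^2\big)$$
commutes with $Z$. Finally
$$J^2\Delta(Z-1)=\Delta\,Z(Z+1)(Z-1)=\Delta(Z+1)J^2,$$
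which proves (3.2).

### B The size of the Q-operators

Expand (2.2) on the sector with $m$ down spins. A term contributing to $z^{m-j}$ raises $h\le j$ spins and lowers $h$ spins. At $j-h$ further sites it takes the $z$-independent part of the lower diagonal entry. There are at most $(j+1)N^{2j}$ such choices.

Each choice gives a spin operator of norm at most one. It is multiplied by at most $2^j$ averages of at most $2j$ oscillators, with coefficients at most $(A+1)^j$. By Wick's theorem each average is at most $(cj/|\theta|)^j$, with an absolute constant $c$.

The coefficient of $z^{m-j}$ therefore has norm at most
$$\big(c'N^3(A+1)/|\theta|\big)^j,$$
with another absolute constant $c'$. This also holds for complex $\xi$ with $|\xi_k|\le A$ and for complex $\theta\ne0$ near $[0,\pi/2]$. The same bound applies to $\mathbf p$.

### C Circuit primitives

A *block encoding* of $\mathbf O$ with normalization $\alpha$ is a circuit whose compression to the zero state of its ancillas is $\mathbf O/\alpha$. We use the following results of [20].

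- Adjoints, products and linear combinations of block encoded operators are block encoded. The normalizations multiply or add accordingly.
- For Hermitian $\mathbf O$, the operator $e^{i\tau\mathbf O}$ is implemented with error $\epsilon$ by $O(\alpha|\tau|+\log1/\epsilon)$ uses of the encoding.
- If $\alpha=1$ and all singular values of $\mathbf O$ are at least $\frac13$, its unitary polar factor is implemented with error $\epsilon$ by $O(\log1/\epsilon)$ uses.

For a tame operator, each $M_k/(1+1/N)$ is an explicit contraction on a space of polynomial dimension. With one ancilla it dilates to a unitary, which can be compiled with error $\epsilon$ into $\mathrm{poly}(N,\log1/\epsilon)$ gates.

Now prepare a maximally entangled state of $V$ with a copy of $V$, apply these unitaries and $g$, and undo the preparation. This encodes $\operatorname{tr}_V[gM_1\cdots M_N]$ with normalization at most $e\dim V$. So all the $\mathbf O_a$ have block encodings of polynomial size and normalization.

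Controlling the exponentials in $\mathbf V_e(s')\mathbf V_e(s)^\dagger$ on $KM$ sign qubits in uniform superposition encodes $\mathbf X$ with normalization one. The third result then gives its polar factor.
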